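# Strongly convergent permutation representations of hyperbolic 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Louder and Magee proved that finitely generated fully residually free groups have permutation representations converging strongly to the regular representation. We prove the same for fundamental groups of orientable finite-volume hyperbolic 3-manifolds, and for finitely generated groups that are fully residually a given closed orientable hyperbolic 3-manifold group. Consequently, every closed orientable hyperbolic 3-manifold has finite covers with asymptotically optimal new spectral gap.

## 1. Results

For a finite $\Gamma$-set $X$, let $\pi_X$ be the representation of $\Gamma$ on the mean-zero functions on $X$. Call $\Gamma$ **PPF** (purely permutation field) if there are finite $\Gamma$-sets $X_i$ with
$$\|\pi_{X_i}(z)\|\to\|\lambda_\Gamma(z)\|\qquad\text{for all }z\in\mathbb C[\Gamma].$$
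This property passes to subgroups.

**Previous work.** Free groups are PPF by Bordenave and Collins [BC], and limit groups by Louder and Magee [LM]. Uniformly random actions converge strongly for surface groups [MPV] and for free products of finite groups [BJ].

For hyperbolic 3-manifold groups, Magee and Thomas [MT] found strongly convergent *unitary* representations. Gao, Kunnawalkam Elayavalli, Manzoor and Patchell [GKMP] obtained ones with finite image. Both proofs pass through right-angled Artin groups, which need not be PPF: $F_2\times F_2\times F_2$ is not [M]. Applications to covering spaces need permutation representations, and to my knowledge their existence has remained open for closed hyperbolic 3-manifold groups.

**Theorem 1.** *The following groups are PPF:*

- *(a) cocompact lattices in $\mathrm{PSL}_2(\mathbb C)$;*
- *(b) fundamental groups of orientable finite-volume hyperbolic 3-manifolds;*
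- *(c) finitely generated fully residually $\Gamma$ groups, where $\Gamma$ is the fundamental group of any closed orientable hyperbolic 3-manifold.*

Since $\Gamma$ contains all finitely generated free groups, (c) contains the main theorem of [LM].

**Corollary 2.** *Every closed orientable hyperbolic 3-manifold $M$ has connected finite covers $M_i$, of degree tending to infinity, whose new Laplace eigenvalues are all at least $1-o(1)$. If $\lambda_1(M)\ge1$, then $\lambda_1(M_i)\to1$.*

The value $1$ is the bottom of the spectrum of $\mathbb H^3$ and is optimal. By [CW], $\lambda_1(M)\ge\pi^2/\operatorname{diam}(M)^2-(\pi-2)$, so the last hypothesis holds when $\operatorname{diam}M\le2$. The Weeks manifold, whose diameter has been computed numerically as about $0.84$ [I], is an example. The best bound I know of previously for a sequence with volume tending to infinity is $975/1024$, for congruence manifolds [BB].

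A **weight** on $\Gamma$ is a symmetric, nonnegative, finitely supported function whose support generates $\Gamma$. Theorem 1 follows from two independent results.

**Theorem A.** *Let $\Gamma$ be a non-elementary torsion-free hyperbolic group or a cocompact lattice in $\mathrm{PSL}_2(\mathbb C)$, acting properly and cocompactly on a CAT(0) cube complex. Take finitely many triples $(z,\mu,s)$, where $z=z^*\in\mathbb C[\Gamma]$, $\mu$ is a weight, $|z|\le\mu$ pointwise, and $s>\|\lambda_{\Gamma/H}(\mu)\|$ for every hyperplane stabilizer $H$. Then some finite $\Gamma$-set $X$ with $|X|\ge2$ satisfies $\|\pi_X(z)\|\le s$ for all the triples.*

**Theorem B.** *Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be a cocompact lattice. Take finitely many pairs $(\mu,s)$ with $\mu$ a weight and $s>\|\lambda_\Gamma(\mu)\|$. Then $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex such that $\|\lambda_{\Gamma/H}(\mu)\|<s$ for all the pairs and all hyperplane stabilizers $H$.*

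The proof of Theorem A uses Friedman's removal of tangles [F], a predimension in the style of Hrushovski, and a variant of the polynomial method [CGTV]. The proof of Theorem B randomly bends Kahn–Markovic surfaces [KM]. Its moment argument is in the spirit of Shmerkin and Suomala's work on random fractals.

## 2. Deduction of Theorem 1 and Corollary 2

**Proof of (a).** Let $0\ne z=z^*$. The rapid decay property of hyperbolic groups gives
$$\|\lambda(|z^m|)\|\le Cm^C\|z^m\|_2\le Cm^C\|\lambda(z)\|^m .$$
Enlarge $|z^m|$ slightly to a weight. Theorems B and A give $X$ with $\|\pi_X(z)\|^m\le2Cm^C\|\lambda(z)\|^m$, simultaneously for finitely many $z$. Letting $m\to\infty$ and diagonalizing, we get $\limsup_i\|\pi_{X_i}(z)\|\le\|\lambda(z)\|$ for all $z$. Since $C^*_r(\Gamma)$ is simple [BCH], this implies strong convergence, as in [LM, §5].

**Proof of (b) and (c).** We use the power trick of [LM]. Let $\Lambda$ be the group in question. It suffices to find homomorphisms $\psi_r$ from $\Lambda$ to cocompact lattices, injective on the word ball of radius $r$, such that
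$$\|\lambda(\psi_ra)\|\le Cr^C\|a\|_2\quad\text{for $a$ supported in that ball.}\tag{1}$$
Indeed, taking $a=(z^*z)^m$ with $m$ proportional to $r$ gives
$$\|a\|_2^{1/2m}\le\|\lambda(\psi_rz)\|\le(Cr^C\|a\|_2)^{1/2m}.$$
Both sides tend to $\|\lambda_\Lambda(z)\|$. Now apply (a) and diagonalize.

In case (c), Solie [So] proved that there are homomorphisms to $\Gamma$, injective on the $r$-ball, that send the generators to elements of length polynomial in $r$. Rapid decay gives (1).

In case (b) we may assume there are cusps. Thurston's Dehn filling theorem gives homomorphisms onto cocompact lattices that converge to the given representation, with injectivity radius at a base point $o$ bounded below. They are eventually injective on each ball.

Let $g$ lie in the image of the $r$-ball and let $h$ be any element of the target. A path of length $O(r)$ staying near the orbit of $o$ joins $o$ to $go$, so $[o,go]$ stays within $O(\log r)$ of the orbit. Choose $g_1o$ within $O(\log r)$ of the centre of the triangle $o,go,gho$, and write
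$$g=g_1g_2,\qquad h=g_2^{-1}g_3,\qquad gh=g_1g_3.$$
By volume, each of $g,h,gh$ has at most $Cr^C$ factorizations arising this way. Hence $\sum|a(g)\xi(h)\eta(gh)|$ is bounded by the trace of a product of three matrices, with Hilbert–Schmidt norms at most $Cr^C$ times $\|a\|_2,\|\xi\|_2,\|\eta\|_2$. This proves (1). ∎

**Proof of Corollary 2.** Use the covers defined by the $X_i$. Strong convergence forces $|X_i|\to\infty$. For a fundamental domain $F$, the heat operator $e^{-\Delta}$ on new functions is $\sum_g a_g\otimes\pi_{X_i}(g)$. Here the $a_g$ are compact operators on $L^2(F)$, independent of $i$, with $\sum\|a_g\|<\infty$.

Strong convergence defines a $*$-homomorphism on $C^*_r(\Gamma)$, which is completely contractive. So the limsup of these norms is at most
$$\Big\|\sum a_g\otimes\lambda(g)\Big\|=\|e^{-\Delta_{\mathbb H^3}}\|=e^{-1}.$$
This gives the eigenvalue bound and connectedness. Cheng's inequality gives $\limsup\lambda_1(M_i)\le1$. ∎

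## 3. Green functions

For a weight $\mu$ and $s>\|\lambda(\mu)\|$, put $G_s=\sum_{k\ge0}s^{-k}\mu^{*k}\in\ell^2(\Gamma)$. The sum $\sum_{h\in H}G_s(h)$ converges if $s>\|\lambda_{\Gamma/H}(\mu)\|$ and diverges if $s<\|\lambda_{\Gamma/H}(\mu)\|$.

Suppose $\Gamma$ acts geometrically on a space with base point $o$. Let $G_s(x,y)$ be the sum of $G_s(g^{-1}h)$ over $go$ and $ho$ within a fixed large distance of $x$ and $y$ respectively. This function is symmetric and $\Gamma$-invariant, and it has the following properties.

- **(G1)** Moving $x$ or $y$ a bounded distance changes $G_s(x,y)$ by a bounded factor.
- **(G2)** $\sum_yG_s(x,y)^2\le C$, where $y$ ranges over a 1-separated set.
- **(G3)** $G_s(x,x')\le CG_s(x,y)G_s(y,x')$ for $y$ on a geodesic from $x$ to $x'$. This is Ancona's inequality [An].
- **(G4)** If $s'>s$, then $G_{s'}(x,y)\le Ce^{-\kappa\operatorname{dist}(x,y)}G_s(x,y)$ for some $\kappa>0$, because $\mu$ has finite support.

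## 4. Proof of Theorem A

We treat one triple. The parameters need only be sufficiently small or large, and the construction succeeds with probability tending to one. It therefore handles finitely many triples at once.

Choose $\max_H\|\lambda_{\Gamma/H}(\mu)\|<s_0<s_1<s_2<s$ and put $G=G_{s_0}$. Fix $0<\varepsilon<\kappa/7$, where $\kappa$ comes from (G4) for $s_0,s_1$. The other parameters are chosen in the order $\ell_0,\Gamma_1,\ell_1,\Gamma_2,L,L_0,N$.

### 4.1. Walls, colours and labels

Subdivide the complex so that there are no inversions. This can only shrink hyperplane stabilizers. We use the edge metric, call hyperplanes *walls*, and write $\mathcal W(b,a)$ for the set of walls separating two vertices.

Given a base vertex $b$, write $w'<w$ if $w'$ separates $b$ from the carrier of $w$. We use these standard facts.

- Two walls in $\mathcal W(b,a)$ either cross or are comparable.
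- Geodesics from $b$ to $a$ correspond to linear extensions of this order. Their vertices correspond to downward closed subsets.
- If $w'$ is immediately below $w$, their carriers meet.
- Elements of infinite order have combinatorial axes [H].

Both classes of groups in Theorem A also have the following standard property. For lattices it is transferred from $\mathbb H^3$, where elliptic elements have axes too.

**(Ax)** For every $\gamma\ne1$ there is a geodesic line that every geodesic $[p,\gamma p]$ passes within a uniformly bounded distance of.

For a finite-index normal subgroup $\Gamma_1$, let $V$ be the set of $\Gamma_1$-orbits of walls, called **colours**. Join two colours if they have crossing representatives. Let $\operatorname{st}(u)$ consist of $u$ and its neighbours. A geodesic is **thin** if all its colours lie in one set $\operatorname{st}(u)$. Thinness is $\Gamma$-invariant.

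**Lemma 3.** *We can choose $\Gamma_1$ torsion-free so that:*

1. *Crossing walls have different colours. If distinct non-crossing walls $w,w'$ have meeting carriers, then $\operatorname{col}w'\notin\operatorname{st}(\operatorname{col}w)$.*
2. *For each vertex $a$, the sum of $G(a,a')$ over endpoints $a'$ of thin geodesics of length $k$ from $a$ is at most $Ce^{\varepsilon k}$.*

*Proof.* By [A, HW], quasiconvex subgroups of $\Gamma$ are separable. By [Mi], so are their finite products. The set of $\gamma$ for which $w$ and $\gamma w'$ have distance at most $i$ in the crossing graph is a finite union of translates of such products. So, given $\ell_0$, we can arrange the following for $i=0,1,2$. If two walls have carriers within distance $\ell_0$, and their colours have distance at most $i$, then the walls have distance at most $i$ in the crossing graph. The cases $i=0,1$ give part 1.

By the case $i=2$, the endpoints of a thin geodesic of length at most $\ell_0$ are connected through three carriers. By hyperbolicity, the geodesic splits into at most three pieces, each uniformly close to one carrier. Since $\sum_HG_{s_0}<\infty$, the sum of $G(a,a')$ over such geodesics is at most a constant $C_0$ independent of $\ell_0$. By (G3), the sum in part 2 is at most $(CC_0)^{1+k/\ell_0}$. Take $\ell_0$ large. ∎

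Part 1 implies:
$$\text{between two occurrences of a colour $u$ on a geodesic there is a colour outside }\operatorname{st}(u).\tag{2}$$
Indeed, take a wall immediately above the first occurrence and below the second.

**Lemma 4.** *Given $\ell_1$, there is a finite-index $\Gamma_2\le\Gamma_1$, normal in $\Gamma$, whose orbits $\operatorname{lab}w=\Gamma_2w$, called labels, satisfy:*

1. *Distinct walls with carriers within distance $2\ell_1$ have different labels.*
2. *Two non-thin geodesics with the same sequence of labels are $\Gamma_2$-translates.*

*Proof.* Let $W$ be the right-angled Coxeter group of the colour graph. Reading colours along paths from a vertex $o$ defines a map $\iota$ from vertices to $W$. The map $\gamma\mapsto\iota(\gamma o)$ is a homomorphism on $\Gamma_1$.

The group $W$ acts on the $\Gamma_1$-orbits of vertices: $u$ crosses the edge of colour $u$ if there is one, and otherwise does nothing. Lemma 3(1) gives the relations. This is the canonical completion of [HW].

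Let $W_0$ be a fully invariant finite-index subgroup of $W$ that lies in the kernel of this action and contains no nontrivial element of length at most $4\ell_1+2$. Let $\Gamma_2$ be its preimage. It is normal in $\Gamma$, since $\Gamma$ acts on the colour graph by automorphisms. Write $\overline W_S$ for the subgroup of $W/W_0$ generated by $S\subset V$. If $a,a'$ lie in carriers of walls with the same label, of colour $u$, then
$$\iota(a)^{-1}\iota(a')\in\overline W_{\operatorname{st}(u)}.\tag{3}$$

If part 1 failed, some geodesic would read $uxu$ with $|x|\le2\ell_1$ and $[u,x]\in W_0$. By (2), $uxu$ is reduced, so $[u,x]\neq1$. This contradicts the choice of $W_0$.

For part 2, let the geodesics be $(a_i)$ and $(a_i')$, with colours $u_i$. By (3), the element $\iota(a_i)^{-1}\iota(a_i')$ of $W/W_0$ commutes with $u_{i+1}$. It is therefore independent of $i$ and lies in every $\overline W_{\operatorname{st}(u_i)}$. The standard retractions of $W$ descend to $W/W_0$, so $\overline W_S\cap\overline W_{S'}=\overline W_{S\cap S'}$. Non-thinness means $\bigcap_i\operatorname{st}(u_i)=\emptyset$, so the element is trivial.

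The action on vertex orbits now gives $a_0'=\gamma a_0$ with $\gamma\in\Gamma_1$, and then $\gamma\in\Gamma_2$. A path is determined by its initial vertex and its colours. ∎

### 4.2. The random action

Put $Q=\Gamma/\Gamma_2$ and $d=|Q||V|$. Let $A$ be an $\mathbb F_2$-vector space of size $N$.

A **query** is a pair $B=(l,a)$ consisting of a label $l$ and an *input* $a\in A$. If $l$ has colour $v$, choose independent uniform *outputs* $f_u(B)\in A$ for $u\notin\operatorname{st}(v)$. Define $T_l:A^V\to A^V$ by
$$(T_l\xi)_u=\begin{cases}\xi_u+f_u(l,\xi_v),&u\notin\operatorname{st}(v),\\ \xi_u,&u\in\operatorname{st}(v).\end{cases}$$
These maps are involutions. Those with adjacent colours commute, because neither changes the coordinate the other reads.

Let $X$ be the set of families $x=(x_q)_{q\in Q}$ of maps from vertices to $A^V$ such that
$$x_q(a')=T_{\operatorname{lab}(qw)}\,x_q(a)\quad\text{for every edge $aa'$ dual to a wall }w.$$
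The complex is simply connected, so evaluation at any vertex identifies $X$ with $A^d$. The group $\Gamma$ acts on $X$ by
$$(gx)_q(a)=x_{qg}(g^{-1}a).$$

Fix $x$ and a base vertex $b$. A **position** is a pair $(q,w)$. Its colour is $u=\operatorname{col}(qw)$, and its query is
$$B(q,w)=(\operatorname{lab}(qw),\,x_q(a)_u),$$
where $a$ is any vertex in the carrier of $w$.

To track coincidences, take formal basis vectors $e_{q,u}$ and $e_{B,u}$ over $\mathbb F_2$, standing for $x_q(b)_u$ and $f_u(B)$. Then $x_q(a)_u$ is the value of
$$\phi_u(q,a)=e_{q,u}+\sum_{w\in\mathcal W(b,a),\ \operatorname{col}(qw)\notin\operatorname{st}(u)}e_{B(q,w),u}.$$
For a position of colour $u$, put $\phi(q,w)=\phi_u(q,a)$ with $a$ in the carrier of $w$. This involves only walls below $w$.

A finite set $D$ of positions is **closed** if $(q,w)\in D$ and $w'<w$ imply $(q,w')\in D$. Let $\operatorname{Rel}(D)$ be the span of the differences $\phi(q,w)-\phi(q',w')$ over pairs of positions in $D$ with equal queries.

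When $f$ and $x$ are random, the outputs of successive distinct queries are independent and uniform. So a given pattern of equal queries on $D$ has probability at most $N^{-\dim\operatorname{Rel}(D)}$. Each further independent linear condition costs another factor $N^{-1}$.

### 4.3. Tangles

For a set $K$ of queries, let $S_u(K)\le\mathbb F_2\oplus A$ be spanned by the vectors $(1,a)$, for inputs $a$ of queries of colour $u$, and the vectors $(0,f_u(B))$. Put
$$\delta(K)=\sum_u\dim S_u(K)-\#\{(B,u):B\in K,\ f_u(B)\text{ is defined}\}.$$
This function is submodular. Conditionally on $f|_{K_0}$,
$$\mathbb E\,\#\{K\supset K_0:\ |K|\le t,\ \delta(K)\le\delta(K_0)-m\}=O_t(N^{-m}).\tag{4}$$
Indeed, each additional input or output either raises a dimension and has at most $N$ choices, or has $O_t(1)$ choices. Each prescribed output has probability $1/N$.

A **tangle** is a set $K$ with $|K|\le L_0$ that is minimal subject to $\delta(K)<0$. Let $\Omega$ be the event that there are no tangles. By (4), $\mathbb P(\Omega)\to1$. By submodularity and minimality,
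$$\delta(K\cup\Theta)\le\delta(K)-1\quad\text{for every tangle }\Theta\not\subset K.\tag{5}$$

On $\Omega$, for every $x$ and every base vertex,
$$\dim\operatorname{Rel}(D)\le2|V|\quad\text{if $D$ is closed, $|D|\le L_0$, and $D$ involves at most two values of $q$.}\tag{6}$$
To see this, let $K$ be the set of queries of $D$. Send $e_{q,u}\mapsto(1,x_q(b)_u)$ and $e_{B,u}\mapsto(0,f_u(B))$, in the $u$-th copy of $\mathbb F_2\oplus A$. This map kills $\operatorname{Rel}(D)$, and its image contains $\bigoplus_uS_u(K)$. Thus $0\le\delta(K)\le2|V|-\dim\operatorname{Rel}(D)$.

We take $L_0$ to be twice the maximal number of walls meeting a ball of radius $L$.

### 4.4. Repeated queries constrain the path

**Lemma 5.** *Let $D_0\subset D$ be closed, with $\operatorname{Rel}(D_0)=\operatorname{Rel}(D)$. Call a position of $D$ old if its query occurs in $D_0$, and new otherwise.*

1. *A position above a new position is new and has a different query from it.*
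2. *If two new positions have the same query, then the new positions at or below each of them form isomorphic posets, by an isomorphism preserving queries.*

*Proof.* No variable of a new query occurs in $\operatorname{Rel}(D)$ or in $\phi(D_0)$.

For part 1, let $(q,w')$ be new and $w'<w$, where $(q,w)$ has colour $u$. Induct on the number of walls below $w$. By induction, the new positions below $w$ have distinct queries, and one of them is immediately below $w$. Its colour is outside $\operatorname{st}(u)$, so its variable occurs in $\phi(q,w)$. Hence $(q,w)$ is new.

If $w'$ and $w$ had the same query, take a wall immediately above $w'$ and below $w$. Its new variable would occur in $\phi(q,w)-\phi(q,w')\in\operatorname{Rel}(D)$, which is impossible.

For part 2, the two vectors $\phi$ contain the same new variables. So the new predecessors with colour outside $\operatorname{st}(u)$ have the same queries on both sides. Every new predecessor lies at or below one of these. By induction, the set of new queries at or below a new position depends only on its query. By part 1, these sets determine the order. ∎

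**Lemma 6.** *Let $D$ be a union of $t$ sets $\{q\}\times\mathcal W(b,a)$, with $\dim\operatorname{Rel}(D)\le r$. For any vector $\eta$, at most $|V|2^r(t+r)(2\ell+1)$ queries occur at positions of $D$ whose vector $\phi$ is within Hamming distance $\ell$ of $\eta+\operatorname{Rel}(D)$.*

*Proof.* List the positions along $t$ geodesics, one geodesic after another. Delete the at most $r$ steps at which $\operatorname{Rel}$ grows. None of these is the first occurrence of a query. At most $t+r$ segments remain, and Lemma 5 applies to each, with $D_0$ the set of all earlier positions.

List the new positions of colour $u$ in one segment. By (2) and Lemma 5(1), the vectors of the $i$-th and $j$-th have Hamming distance at least $|i-j|$. So a ball of radius $\ell$ contains at most $2\ell+1$ of them. Finally, vectors of positions with equal queries agree modulo $\operatorname{Rel}(D)$, which has at most $2^r$ elements. ∎

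Write $D(y)=Q\times\mathcal W(b,y)$.

**Lemma 7.** *For suitable $\ell_1$ and all large $L$, the following holds on $\Omega$. Fix $x,q,b$ and a vertex $y$ with $\dim\operatorname{Rel}D(y)\le d$. There is a set $Z(y)$ of at most $e^{3\varepsilon L}$ vertices with the following property.*

*Suppose a geodesic from $b$ through $y$ ends at $y^+$, where $0<\operatorname{dist}(y,y^+)\le L$ and $\operatorname{Rel}D(y^+)=\operatorname{Rel}D(y)$. Let $w$ be its last wall. Suppose $B(q,w)=B(q',w')$ for another position $(q',w')\in D(y^+)$. Then some geodesic from $y$ to $y^+$ passes through $Z(y)$ and continues from there by at most two thin pieces.*

*Proof.* *A preliminary count.* For $q'\in Q$, use $y$ as base vertex and let
$$E=\{q,q'\}\times\bigcup_{\operatorname{dist}(y,a)\le L}\mathcal W(y,a).$$
By (6), there is a union $E_0\subset E$ of at most $4|V|+1$ geodesics from $y$ with $\operatorname{Rel}E_0=\operatorname{Rel}E$. One of these geodesics may be prescribed. Let $O$ be the set of vertices $a$ within distance $L$ of $y$ such that $\{p\}\times\mathcal W(y,a)$ is entirely old, for $p=q$ or $p=q'$.

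Extend an old geodesic ending at $a$ by at most $\ell_1$ old steps. By Lemma 6, with $\eta=\phi_u(p,a)$ for $u\in V$, at most $C_1\ell_1$ queries are available. Here $C_1$ depends only on $|V|$. By Lemma 4(1), at most $C_1\ell_1$ walls are available.

The endpoint is determined by the maximal walls crossed, and these pairwise cross. So there are at most $(C_1\ell_1+1)^{\dim}$ endpoints, where $\dim$ is the dimension of the complex. Choose $\ell_1$ so that this is at most $e^{\varepsilon\ell_1}$. Then $|O|\le Ce^{\varepsilon L}$.

Let $c$ be the vertex for which $\mathcal W(y,c)$ consists of the walls at or below $w$. It lies on a geodesic from $y$ to $y^+$. Both $c$ and $y^+$ lie in the carrier of $w$, so $[c,y^+]$ is thin.

*Case 1: $w'\in\mathcal W(b,y)$.* Apply Lemma 6 to $D(y)$, with base $b$ and $\eta=\phi_u(q,y)$. It leaves at most $CL$ possibilities for $B(q,w)$. For each of these that occurs in $E$, choose $E_0$ to contain it. Lemma 5(1) gives $c\in O$. Put these sets $O$ into $Z(y)$.

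*Case 2: $w'\in\mathcal W(y,y^+)$.* Fix one $E_0$ for each $q'$, and put its set $O$ into $Z(y)$. If $(q,w)$ is old, then $c\in O$.

Otherwise, let $a\in O$ be the vertex corresponding to the old predecessors of $(q,w)$. Define $a'\in O$ and $c'$ in the same way from $(q',w')$. By Lemma 5(2), there are geodesics $[a,c]$ and $[a',c']$ whose translates by $q$ and $q'$ have the same labels. If they are thin, we are done.

If they are not thin, Lemma 4(2) gives $\gamma\in\Gamma$ carrying $[a',c']$ to $[a,c]$, with image $q^{-1}q'$ in $Q$. Since $(q,w)\neq(q',w')$, we have $\gamma\ne1$. Given $a$ and $a'$, there are boundedly many such $\gamma$.

Put $h(\cdot)=\operatorname{dist}(y,\cdot)$. By hyperbolicity, each of $a,a',c,c'$ is uniformly close to the point of the same height on a fixed geodesic $\sigma=[y,y^+]$. By symmetry assume $h(a')\le h(a)$, so that $h(c')\le h(c)$.

- If $h(c')\le h(a)$, then $c'$ is uniformly close to any geodesic $[y,a]$.
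- Otherwise $a',a,c',c$ occur in this order along $\sigma$. By (Ax), $\sigma$ comes close to the line of $\gamma$ between $a'$ and $a$, and again between $c'$ and $c$. Hence $c'$ is uniformly close to that line.

So $(a,a',\gamma)$ leaves $O(L)$ possibilities for $c=\gamma c'$. Put them into $Z(y)$. In total $|Z(y)|\le CLe^{2\varepsilon L}$, with $C$ independent of $L$. ∎

### 4.5. Counting bad fixed points

Let $\mathcal A_k(b)$ be the set of $g\in\Gamma_2\setminus\{1\}$ with an axis through $b$ and translation length $k$. For each such $g$, fix a geodesic $\sigma_g$ from $b$ to $gb$.

A position of $D(gb)$ is **single** if no other position of $D(gb)$ has the same query. A *single run for $q$* is a subpath of $\sigma_g$ all of whose positions $(q,w)$ are single. Call $(g,x)$ **bad** if $gx=x$, $\dim\operatorname{Rel}D(gb)\le d$, and there is a $q$ for which every single run is thin.

**Lemma 8.** *For large $L$, on $\Omega$ and for every $x$,*
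$$\sum_{g\in\mathcal A_k(b),\ (g,x)\text{ bad}}G(b,gb)\le C_Le^{5\varepsilon k}.$$

*Proof.* Fix the index $q$ that witnesses badness. Since $gx=x$, translation by $g^{-1}$ preserves queries. It carries the reverse of $\sigma_g$ to a geodesic starting at $b$. Reversal does not change $\dim\operatorname{Rel}$, since it is a change of the variables $e_{q,u}$. So Lemma 7 applies in both directions, with the same sets $Z(\cdot)$.

Cut $\sigma_g$ into windows of length $L$, the last possibly shorter. Call a window *exceptional* if $\operatorname{Rel}$ grows in it, in either direction. There are at most $2d$ such windows.

Split each other window into three possibly empty parts. The first ends with the last step whose $q$-position shares its query with another position at the same or an earlier step. The third begins with the first remaining step whose $q$-position is not single. That position has a partner at a later step. The middle part is a single run, hence thin.

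Apply Lemma 7 forwards to the first part and backwards to the third. This replaces the window by a geodesic with the same endpoints, consisting of:

- a piece of type F, whose endpoint has at most $e^{3\varepsilon L}$ choices when read forwards;
- at most five thin pieces;
- a piece of type B, which has the same property when read backwards.

Fix the lengths and types of all pieces. There are at most $(L+2)^7$ choices per window. Let $G_i$ be the value of $G$ at the endpoints of piece $i$. By (G3) and Cauchy–Schwarz, the sum is at most $C_LC^{k/L}$ times
$$\Big(\sum_g\prod_{\text{B}}G_i^2\prod_{\text{thin}}G_i\Big)^{1/2}\Big(\sum_g\prod_{\text{F}}G_i^2\prod_{\text{thin}}G_i\Big)^{1/2}.$$

Bound the first sum by choosing endpoints forwards. An F piece contributes $e^{3\varepsilon L}$. A B piece contributes $C$, by (G2). A thin piece of length $\ell$ contributes $Ce^{\varepsilon\ell}$, by Lemma 3. An exceptional window contributes $C_L$. Bound the second sum in the same way backwards.

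The total is at most $C_L(CL^7e^{4\varepsilon L})^{k/L}$, with $C$ independent of $L$. This proves the lemma for large $L$. ∎

### 4.6. Expansions in $1/N$

A *linear test* asks whether an $\mathbb F_2$-linear combination of independent uniform samples from $A$ vanishes.

**Lemma 9.** *Suppose an event $\mathcal E$, depending on $f$ and a uniform $x\in X$, is decided by a procedure, independent of $N$, that evaluates $f$ at most $m$ times and makes at most $m$ adaptive linear tests, where $m\ge2$. For every $r$ and all $N\ge m^{C_r}$,*
$$\mathbb P(\Omega\cap\mathcal E)=\sum_{j<r}c_jN^{-j}+O(m^{C_r}N^{-r}),\qquad|c_j|\le m^{C_r}.$$

*Proof.* First omit $\Omega$. Sample $f$ as it is needed, comparing each query with the earlier ones. This uses $m'=O(m^2)$ tests in total.

Suppose some linear equations have been imposed. The next test is either implied by them or independent of them. In the second case the acceptance probability is
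$$P_{\rm no}+N^{-1}(P'_{\rm yes}-P'_{\rm no}).$$
Here the subscripts denote the two continuations of the procedure, and a prime means that the tested equation is also imposed. By induction, the probability is a polynomial in $1/N$ whose $j$-th coefficient is at most $(2m')^j$ in absolute value.

Let $Y$ be the number of tangles. Bonferroni's inequality gives
$$\Big|1_\Omega-\sum_{i<J}(-1)^i\tbinom Yi\Big|\le\tbinom YJ.$$
A union of $J$ distinct tangles has at least $\log_2J$ elements. By (5), it has $\delta\le-(\log_2J)/L_0$. So (4) gives $\mathbb E\binom YJ=O(N^{-r})$ for some $J=J(r)$.

Each $\mathbb E[\binom Yi1_{\mathcal E}]$ is a fixed finite linear combination of terms $N^t\,\mathbb P(\mathcal E')$. Here $\mathcal E'$ samples $t\le JL_0$ further inputs and makes boundedly many further evaluations and tests. Apply the first part to these terms. Positive powers of $N$ cancel because probabilities are bounded. ∎

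We also use the following consequence of inverting a Vandermonde matrix:
$$|c_j|\le C_rN_1^{\,j}\max_{0\le i<r}\Big|\sum_{l<r}c_l(2^iN_1)^{-l}\Big|.\tag{7}$$

For $g\in\Gamma_2$, let $\alpha_j(g)$ be the coefficients in the expansion of
$$N^{-d}\,\mathbb E[1_\Omega(\operatorname{Fix}_X(g)-1)]=\mathbb P(\Omega,\,gx=x)-N^{-d}\,\mathbb P(\Omega).$$
They are invariant under conjugation by $\Gamma$.

**Proposition 10.** *For $j\le d$, we have $\sum_{g\in\Gamma_2}G_{s_1}(g)|\alpha_j(g)|<\infty$.*

*Proof.* Call $g\in\mathcal A_k(b)$ *almost thin* if, for some $u$, at most $L_0$ steps of $\sigma_g$ have colour outside $\operatorname{st}(u)$. By Lemmas 3 and 9, these elements contribute at most $Ck^Ce^{\varepsilon k}$ to $\sum_{\mathcal A_k(b)}G(b,gb)|\alpha_j(g)|$.

For any other fixed $g\in\mathcal A_k(b)$, we claim that as $N\to\infty$,
$$\mathbb P(\Omega,\,gx=x)=N^{-d}+\mathbb P(\Omega,\,(g,x)\text{ bad})+o(N^{-d}).\tag{8}$$
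The condition $gx=x$ consists of the $d$ *closing equations* $x_q(gb)_u=x_q(b)_u$. Patterns with $\dim\operatorname{Rel}>d$ contribute $O(N^{-d-1})$. Two kinds of patterns that are not bad remain.

*Some query repeats, and each $q$ has a non-thin single run.* For each $q$, use periodicity to shift the fundamental segment of the axis so that it ends with that run. The values of the $x_q$ at the new starting vertices are again uniform and independent of $f$.

Each closing equation now contains a variable from a run that occurs in no other closing equation and in no equation between queries. The equations between queries have rank at least one. This is clear if they involve two different values of $q$. Otherwise it follows from Lemma 5(1) with $D_0=\emptyset$. So these patterns contribute $O(N^{-d-1})$.

*All positions are single.* The closing equations have disjoint supports, each of size greater than $L_0$. By (2), applied to both arcs between two positions on the closed path, they force no equality of queries. So this pattern, together with $gx=x$, has probability $(1+o(1))N^{-d}$.

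Condition on this event, and let $K$ be the set of its queries. With probability $1-o(1)$, the outputs of any $L_0$ queries of $K$ are linearly independent, so $K$ contains no tangle. By (4) and (5), with probability $1-o(1)$ there is no other tangle either. This proves (8).

By (8), for $j\le d$ the number $\alpha_j(g)$ is also the $j$-th coefficient of $\mathbb P(\Omega,(g,x)\text{ bad})$, to which Lemma 9 applies. Use (7) with $N_1$ a power of two comparable to $e^{\varepsilon k/d}$, and sum using Lemma 8. For $r$ large we obtain
$$\sum_{g\in\mathcal A_k(b)}G(b,gb)|\alpha_j(g)|\le CN_1^d\big(e^{5\varepsilon k}+|\mathcal A_k(b)|\,k^{C_r}N_1^{-r}\big)\le Ce^{6\varepsilon k}.$$
By (G4), the corresponding sums with $G_{s_1}$ are summable over $k$.

Finally, let $g\in\Gamma_2\setminus\{1\}$ be arbitrary, and let $b$ be a vertex nearest to $o$ on an axis of $g$. Its translation length exceeds $\ell_1$, which we may take large. So $[o,go]$ passes uniformly close to $b$ and $gb$, and
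$$G_{s_1}(o,go)\le C\,G_{s_1}(o,b)^2\,G_{s_1}(b,gb).$$
Conjugate $b$ into a finite set of orbit representatives. The sum over conjugators converges by (G2). ∎

### 4.7. The norm bound

Let $\Pi=\pi_X\otimes\lambda_Q$, which contains $\pi_X$. For a polynomial $h$, put
$$\Psi_N(h)=\frac{\mathbb E[1_\Omega\operatorname{Tr}h(\Pi(z))]}{|Q|N^d},\qquad\nu_j(h)=\sum_{g\in\Gamma_2}h(z)(g)\,\alpha_j(g).$$
Since $|z^k|\le\mu^{*k}\le s_1^kG_{s_1}$, Proposition 10 gives $|\nu_j(t^k)|\le Cs_1^k$ for $j\le d$. Cauchy's estimates then give $|\nu_j(h)|\le C\max_{|t|=s_2}|h(t)|$.

Let $I=[-\|z\|_1,\|z\|_1]$. By Mergelyan's theorem there is a real polynomial $p$ such that:

- $0\le p\le1$ on $I$;
- $p\ge0.9$ on $\{t\in I:|t|\ge s\}$;
- $|p|\le2^{-d-1}$ on the complex disc $|t|\le s_2$.

Take $h=p^k$. Then $0\le\Psi_N(h)\le1$ for every $N$. By Lemma 9,
$$\Psi_N(h)=\sum_{j<r}\nu_j(h)N^{-j}+O_r\big(k^{C_r}\|p(z)\|_1^kN^{-r}\big).$$
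Put $N_1=2^{\lceil k/(2d+2)\rceil}$. Fix $r>d$ so large that the error is $O(2^{-(d+1)k})$ for $N\ge N_1$. By (7), $|\nu_j(h)|\le CN_1^j$ for $j<r$. At $N=2^k$ we therefore get
$$N^d\Psi_N(h)\le CN^d2^{-(d+1)k}+CN_1^{d+1}/N\le C2^{-k/2}.$$
If $\|\pi_X(z)\|>s$, then $\operatorname{Tr}h(\Pi(z))\ge0.9^k$. Hence
$$\mathbb P(\|\pi_X(z)\|>s)\le\mathbb P(\Omega^c)+C(0.9\sqrt2)^{-k}\to0.$$
This proves Theorem A. ∎

## 5. Proof of Theorem B

We treat one pair $(\mu,s)$. The union bound below handles finitely many. Choose $\|\lambda(\mu)\|<s_0<s_1<s$, let $G=G_{s_0}$ on $\mathbb H^3$, and fix $0<\varepsilon<\kappa/5$ with $\kappa$ from (G4). Let $M=\Gamma'\backslash\mathbb H^3$, where $\Gamma'\le\Gamma$ is torsion-free of finite index.

Let $R$ be large. Constants $C$ do not depend on $R$. Put
$$D=\lceil R^{1/8}\rceil,\qquad D'=\lceil R^{1/4}\rceil,\qquad T=\lceil R^{1/2}\rceil,\qquad\tau=e^{-2D'}.$$

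### 5.1. Results used

A *perfect surface* is a closed hyperbolic surface glued from pairs of pants with all cuff lengths $R$ and all twists $1$. The lifts of its cuffs to $\mathbb H^2$ are called *leaves*.

**(P1)** [KM, §2] A unit segment crosses $O(R)$ leaves.

**(P2)** [KM, Theorem 1.3 and §2] There is $\epsilon_0>0$ with the following property for large $R$. Representations whose complex half-lengths are within $\epsilon_0$ of $R/2$, and whose complex twists are within $\epsilon_0/R$ of $1$, are quasi-Fuchsian. They depend holomorphically on these coordinates. Their quasiconformal distortion tends to $1$ uniformly as this polydisc is scaled down to its centre.

**(P3)** [KW, §3] There is $a=a(M)>0$ with the following property. Describe an orthogeodesic from a closed geodesic $\gamma\subset M$ to itself by its two end normals $n_0,n_1\in N^1(\gamma)$ and its complex length $w$. In a cube $B$ of side $e^{-aR}$ in these coordinates, with $|\operatorname{Re}w-R/2|\le5$, the number of orthogeodesics is
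$$(1+O(e^{-aR}))\,c_M\int_Be^{2\operatorname{Re}w},$$
uniformly in $\gamma$. This is the standard counting consequence of exponential mixing of the frame flow.

We also use some elementary geometry of perfect pants. The seams have length $O(e^{-R/4})$, and distinct lifts of seams in a lifted pair of pants are at least $R/2$ apart. An essential arc from a cuff to itself has length at least $R/4$. In a lifted pair of pants, every point is within $O(1)$ of a boundary leaf, and a ball of radius $o(R)$ meets at most four boundary leaves.

### 5.2. A randomly bent surface

Choose a trivalent graph of girth at least $R^2$ with at most $e^{CR^2}$ vertices (Erdős–Sachs). Let $S$ be a perfect surface with this pants graph.

Distinct leaves meeting a ball of radius $2T$ cover distinct cuffs. Indeed, a segment between them gives a non-backtracking path of length $O(RT)$ in the graph.

For each cuff choose $t\in\mathbb C$ independently and uniformly in $|t|\le\tau$. For $p,y\in\mathbb H^2\subset\mathbb H^3$, let $E(p,y)$ be the ordered product of the complex translations, by the amounts $t$, along the leaves crossed from $p$ to $y$. This is the usual quakebend cocycle. It changes the twists to $1+t$.

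By (P1), the perturbation per unit length is $O(R\tau)$. So $y\mapsto E(p,y)y$ takes a segment from $p$, of length between $1$ and $2T$, to a path within $o(1)$ of a geodesic segment of the same length. The initial direction changes by $O(R\tau)$.

Let $y_p(\zeta,n)$ be the point at distance $n$ from $p$ in direction $\zeta$. For $g\in\mathrm{PSL}_2(\mathbb C)$ and a set $J$ of directions, define
$$Z_{p,g}(J,n)=e^n\int_JG\big(gp,\ gE(p,y)y\big)\,d\zeta,\qquad y=y_p(\zeta,n).$$
Put $Z(n)=\sup_{p,g}Z_{p,g}(S^1,n)$.

**Proposition 11.** *For large $R$, some choice of the parameters $t$ gives $Z(T)\le e^{3\varepsilon T}$.*

*Proof.* The rays in an arc $J$ of length $O(e^{-m})$ all pass within $O(1)$ of one point at depth $m$. So (G1), (G3) and the cocycle identity give
$$Z_{p,g}(J,n)\le CZ(n-m)\qquad(m\le n\le T).\tag{9}$$

*Step 1: choosing a leaf for each direction.* Fix $p$, and divide the circle into $\lceil e^D\rceil$ equal arcs. For one arc $J$, the points at depth $D$ lie in $O(R)$ lifted pants. Together these have $O(R)$ boundary leaves within distance $2D'$ of those points. Call $\zeta\in J$ *exceptional* if it is within $e^{-D'}$ of an endpoint of one of these leaves.

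For any other $\zeta\in J$, let $\ell(\zeta)$ be the first leaf its ray crosses after depth $D$. The crossing occurs before depth $D'+C$. Otherwise the point at that depth would be within $O(1)$ of one of the listed leaves, making $\zeta$ exceptional.

Both endpoints of $\ell(\zeta)$ are at least $e^{-D'}$ from $\zeta$, so both crossing angles are at least $e^{-D'}$. The leaf cuts off an arc containing $\zeta$, of length less than $\pi$, with an endpoint within $Ce^{-D}$ of $\zeta$. Split the non-exceptional part of $J$ into $J^+$ and $J^-$, according to whether the nearer endpoint lies clockwise or anticlockwise from $\zeta$.

*Step 2: averaging one parameter.* Let $2D'\le n\le T$ and $y=y_p(\zeta,n)$. Condition on all parameters except the parameter $t$ of $\ell(\zeta)$. Then $E(p,y)=E_1U_tE_2$, where $E_1,E_2$ are fixed and $U_t$ is translation along $\ell(\zeta)$.

Since $R\tau\ll e^{-D'}$, the point $E_2y$ has distance $\varrho\ge n-2D'-C$ from that leaf. The probability that $U_tE_2y$ lies in a given unit ball is therefore at most $C\tau^{-2}e^{-2\varrho}$. Cauchy–Schwarz and (G2) give
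$$\mathbb E_t\,G(gp,gE(p,y)y)\le C\tau^{-1}e^{-\varrho}\le Ce^{4D'-n}.\tag{10}$$

*Step 3: few arcs have large sums.* Put $m=\lceil R^2\rceil$. Take arcs $J_1,\dots,J_m$ in anticlockwise order within a quarter circle, separated by a large constant times $e^{-D}$.

For $\zeta_i\in J_i^+$, the leaf $\ell(\zeta_i)$ does not cross the ray to $\zeta_j$ when $j<i$. Since distinct leaves here cover distinct cuffs, its parameter does not affect those rays. Applying (10) in reverse order gives
$$\mathbb E\prod_{i=1}^mZ_{p,g}(J_i^+,n)\le(Ce^{4D'})^m.$$
So all $m$ factors exceed $e^{\varepsilon T}$ with probability at most $e^{-\varepsilon Tm/2}$. The same holds for the $J_i^-$.

By (G1) and invariance, $Z(n)$ is bounded by a constant times a maximum over a finite net. The net uses $e^{CR^2}$ points $p$ and, for each of them, $e^{CT}$ elements $g$ modulo $\Gamma$. There are at most $e^{CDm}$ tuples of arcs, and at most $T$ integers $n$.

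Since $D=o(T)$, a union bound gives parameters for which none of these events occurs. Among any $R^3$ arcs with large sums one could select such a tuple. So, at every net point and every $n$, all but $R^3$ arcs satisfy $Z_{p,g}(J^\pm,n)\le e^{\varepsilon T}$.

*Step 4: recursion.* Apply (9) to the remaining $R^3$ arcs, and to the $O(Re^D)$ exceptional arcs of length $2e^{-D'}$. For $2D'\le n\le T$ this gives
$$Z(n)\le C\big(e^{D+\varepsilon T}+R^3Z(n-D)+Re^DZ(n-D')\big).$$
For $n\le2D'$ we have $Z(n)\le Ce^{2D'}$. Since $\log R\ll D\ll D'\ll T$, induction gives $Z(n)\le e^{2\varepsilon T+\varepsilon n}$. ∎

Fix these parameters $t$.

### 5.3. Realizing the bent surface in $M$

Put $\eta=e^{-aR/10}$. Call a closed geodesic or a pair of pants in $M$ *good* if its complex half-lengths are within $\eta$ of $R/2$. After decreasing $a$ if necessary, exponential mixing and the closing lemma show that good geodesics pass within $o(1)$ of every point of $M$.

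Fix a good geodesic $\gamma$ of half-length $h$. A pair of pants with first cuff $\gamma$, and with its other two cuffs ordered, is determined by the orthogeodesic from $\gamma$ to itself that separates those cuffs. Put $u=n_1-n_0$, lifted to a value near $R/2$. The right-angled pentagon formula gives the other half-lengths:
$$\cosh h_2=\sinh\tfrac u2\,\sinh\tfrac w2,\qquad\cosh h_3=\sinh\big(h-\tfrac u2\big)\sinh\tfrac w2 .$$
The foot of the seam to the second cuff is $n_0+u/2$.

Near the perfect values, $(u,w)\mapsto(h_2,h_3)$ is uniformly bi-Lipschitz. The measure in (P3) is invariant under simultaneous translation of $n_0$ and $n_1$. Divide the torus $N^1(\gamma)$ into congruent cells of size comparable to $\eta^2$, using the underlying primitive geodesic if $\gamma$ is a multiple. By (P3), all cells contain the same positive number of feet of good pants, up to a factor $1+O(\eta^4)$.

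Spread the feet over their cells, then rearrange monotonically in each coordinate. This transports their counting measure to a uniform measure while moving points by $O(\eta^2+R\eta^4)$. The uniform measure is translation invariant. By Hall's theorem, for every $\theta\in\mathbb C$ there is a permutation of these pants that translates feet by $\theta$, up to an error $\eta$.

For each pair of pants of $S$, take one copy of every good marked pair of pants in $M$. At each cuff of $S$, and for each good $\gamma$, the two sides carry the same multiset of feet. This is the doubling trick of [KM]. Match the two sides using $\theta=i\pi+1+t$.

We obtain a finite, possibly disconnected, cover of $S$ with a map to $M$. Its half-lengths and twists are within $\eta$ of those lifted from the bent surface. By (P2), each component gives a $(1+o(1))$-quasi-Fuchsian subgroup $H<\Gamma'$. Every good geodesic is a cuff of some component.

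**Lemma 12.** *For large $R$, each such $H$ satisfies $\sum_{h\in H}G_{s_1}(h)<\infty$.*

*Proof.* Fix $p\in\mathbb H^2$. Normalize the boundary maps of the representations in (P2) to fix three directions equally spaced as seen from $p$. The image of any other boundary point is a holomorphic function of the coordinates and omits three values. By the Schwarz lemma, the boundary maps for $H$ and for the bent surface differ by $O(R\eta)\le e^{-T}$ in the spherical metric.

Up to a Möbius map close to the identity, the boundary map of the bent surface is $\zeta\mapsto\lim_{y\to\zeta}E(p,y)y$. So there is $g\in\mathrm{PSL}_2(\mathbb C)$ with the following property. Every point at distance $T$ on a ray from $gp$ to the limit set of $H$ is within $O(1)$ of some point $gE(p,y)y$ with $y=y_p(\zeta,T)$.

As $p$ varies, the points $gp$ are $O(1)$-dense in the convex hull $\mathcal H$ of the limit set, because the boundary map has a uniformly quasiconformal extension. By (G1), for every $x$ within bounded distance of $\mathcal H$,
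$$\sum_{x'}G(x,x')\le CZ(T)\le Ce^{3\varepsilon T}.$$
Here $x'$ ranges over the points of $\Gamma o$ within bounded distance of $\mathcal H$ and at distance $T+O(1)$ from $x$.

Cut geodesics in $\mathcal H$ into pieces of length $T$ and apply (G3). For large $R$ and $x\in\mathcal H$ we obtain
$$\sum_{h\in H,\ \operatorname{dist}(x,hx)\le n}G(x,hx)\le C_Re^{4\varepsilon n}.$$
Now apply (G4). ∎

### 5.4. The cubulation

Let $\mathcal C_R$ be the family of $\Gamma$-translates of the limit sets of these subgroups. Along a subsequence $R\to\infty$, these families converge to a closed $\Gamma$-invariant family of round circles. The corresponding planes cover $\mathbb H^3$, since good geodesics become dense. So the limit family is uncountable.

By the theorem of Ratner and Shah [RS], the $\Gamma$-orbit of a circle is either closed or dense, and only countably many orbits are closed. Hence the limit family contains every circle.

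Finitely many circles suffice to separate, with a uniform margin, the endpoints of every geodesic meeting a compact fundamental domain. So, for some arbitrarily large $R$, every pair of distinct points of $\partial\mathbb H^3$ is separated by a member of $\mathcal C_R$.

By the criterion of Bergeron and Wise [BW], $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex whose hyperplane stabilizers are commensurable with conjugates of our surface subgroups. By Lemma 12 and (G1), $G_{s_1}$ is summable on each stabilizer $H$. Therefore $\|\lambda_{\Gamma/H}(\mu)\|\le s_1<s$. This proves Theorem B, and with it Theorem 1. ∎
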